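\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\oW}{\overline W}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremstar}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Lorenz flows with critical points and singularities]
{Physical measures for Lorenz flows \\ with critical points and singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider strongly dissipative geometric Lorenz flows whose return maps
have hooks, so that no invariant foliation reduces them to interval maps.
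We prove that, for a set of parameters of positive Lebesgue measure, the
flow has an ergodic SRB measure whose support contains both the
equilibrium and an orbit of tangency, and all periodic orbits through the
cross-section are saddles.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Since the work of Lorenz \cite{Lor}, a basic question about his equations
has been whether their chaotic solutions are described by a physical
measure. Near the classical value $r=28$ the answer is positive
\cite{ABS,GW,Tuc,APPV}. The proof rests on a contracting foliation
preserved by the return map, whose quotient is an expanding interval map
with a singularity. Numerical work shows that this foliation is destroyed
at $r\approx31$, when the cusps in the image of the return map bend into
hooks \cite{HP,Spa,CKO}; see \cite{KKSS} for the same phenomenon in the
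Shimizu--Morioka system. Beyond this point the return map has folds, like
the H\'enon map, as well as a line of discontinuity along which its
derivative is unbounded. The purpose of this paper is to construct
physical measures for geometric models of this regime.

\subsubsection{The one-dimensional model}
Luzzatto and Viana \cite{LV} proposed such geometric models and studied
the interval maps obtained from them by neglecting the contracting
direction. These maps have critical points and singularities. They have
expanding critical orbits for a positive measure set of parameters
\cite{LV,LT}. Absolutely continuous invariant measures were constructed by
D\'\i az-Ordaz, Holland and Luzzatto \cite{DHL} and, under a summability
condition, by Ara\'ujo, Luzzatto and Viana \cite{ALV}, whose paper is our
starting point. Finer statistical properties are proved in \cite{LM}.

In the absence of a foliation, however, the interval map is not a factor
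of the return map, and these theorems do not apply to the flows which
motivated them. Persistence of the attractor of the flow with positive
probability was announced in \cite{LV}, see also \cite{Via}. As far as we
know, no proof of such a result, and no construction of a physical measure
on the attractor, has appeared.

\subsubsection{Folds in dimension two}
For smooth maps the passage from one dimension to two is the theory of
Benedicks and Carleson \cite{BC}, extended in
\cite{MV,BY,WY1,WY2,Tak,Ber}. It requires bounded derivatives. Applied
near a homoclinic tangency of a Lorenz flow it gives small attractors,
which stay away from the equilibrium. The lack of a version allowing
singularities is pointed out in \cite{TW}, which treats a related
one-dimensional problem.

We give a self-contained parameter exclusion which allows the singularity.
Its main feature is that no critical set is constructed. A point whose
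tangent vector has been folded is bound to \emph{its own} orbit, equipped
with a new horizontal vector, and every geometric estimate in the
induction is a comparison of just two orbits. This is useful here because
the singular line may cut an unstable curve before it reaches a critical
point.

\subsection{Statement of results}
Section \ref{C1} defines a \emph{model} and the class $\cF(\epsilon)$ of
families of flows which are $\epsilon$-close to it. Our conditions on the
model are listed in Sections \ref{C2}, \ref{C3} and \ref{C4}. They concern
only the associated interval maps, and are analogous to the Misiurewicz
and transversality conditions of \cite{WY1,WY2}. An invariant probability
measure is \emph{SRB} if it has a positive Lyapunov exponent almost
everywhere and absolutely continuous conditional measures on unstable
manifolds.

\begin{theoremstar}
Fix a model satisfying the conditions below. There is $\iota>0$ such that
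for every small $\rho>0$ there is $\epsilon>0$ with the following
property. For every family $(X_a)\in\cF(\epsilon)$ and every
$a\in[-\rho,\rho]$ outside a set of measure at most $\rho^{1+\iota}$:
\begin{enumerate}
\item $X_a$ has an ergodic SRB measure $\mu_a$, with one positive and one
negative Lyapunov exponent, whose basin has positive volume;
\item the support of $\mu_a$ contains the equilibrium, and it contains a
point of the cross-section $Q$ with a tangent vector $v\neq0$ such that
$|DT_a^nv|\to0$ exponentially both as $n\to+\infty$ and as $n\to-\infty$,
where $T_a$ is the return map;
\item every periodic orbit which meets $Q$ is a hyperbolic saddle.
\end{enumerate}
\end{theoremstar}

The vector in (2) is a tangency between stable and unstable directions.
So the support of $\mu_a$ is a transitive set which contains the
equilibrium, attracts a set of positive volume, and is not
singular-hyperbolic.

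\subsubsection{The flows}\label{C1}
A \emph{model} consists of $C^2$ functions $\ell=\ell(a)$ and
$\beta=\beta(a)$, defined for $a$ in a compact interval around $0$, with
\[
0<\ell<1/2,\qquad \beta>1,
\]
and of two families of curves $g_a^\pm:[0,1]\to(-1,1)^2$ which are $C^2$
in both variables. We consider $C^2$ vector fields $X_a$ on $\RR^3$ given
in the cube $[-1,1]^3$ by
\[
\dot x=x,\qquad \dot y=-\beta y,\qquad \dot u=-\ell u .
\]
(The eigenvalue ratios of the classical Lorenz equations are
$\ell\approx0.23$ and $\beta\approx1.9$.) Let $Q$ be the top face $u=1$.
We assume that the flow outside the cube carries each of the rectangles
$\{x=\pm1,\ 0\le u\le1,\ |y|\le1\}$ into the interior of $Q$, by a
Poincar\'e map $G_a^\pm(u,y)$. The return map to $Q$ is then
\[
T_a(x,y)=G_a^\pm\big(|x|^\ell,\ y|x|^\beta\big)\qquad\text{for }\pm x>0 .
\]
The family belongs to $\cF(\epsilon)$ if $G_a^\pm(u,y)-g_a^\pm(u)$ has
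$C^2$ norm at most $\epsilon$ as a function of $(u,y,a)$. No symmetry is
required. Writing $\varphi_a^\pm$ for the first component of $g_a^\pm$, we
define the interval maps
\[
f_a(x)=\varphi^\pm_a(|x|^\ell)\quad\text{for }\pm x>0,\qquad f=f_0 .
\]

\subsubsection{The critical and singular points}\label{C2}
We assume that $(\varphi_0^\pm)'(0)\ne0$, so that $0$ is a singular point
of order $\ell$. We assume that the set $\cC_0$ of zeros of $f'$ is
nonempty, does not contain $\pm1$, and consists of points where
$f''\neq0$. Put $\cC=\cC_0\cup\{0\}$ and let $d(x)$ be the distance from
$x$ to $\cC$. For item (2) only, we also assume that the iterated
preimages of $0$ are dense in $[-1,1]$, and likewise those of $\cC_0$.

\subsubsection{Expansion away from the critical and singular points}
\label{C3}
We impose on $f$ the expansion hypothesis of \cite{ALV}. There is
$\kappa\in(0,1]$, and for each small $\delta>0$ there are
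$c(\delta),\lambda(\delta)>0$, such that if $d(f^jx)>\delta$ for
$0\le j<n$ then
\begin{equation}\label{ue}
|Df^n(x)|\ge c(\delta)e^{\lambda(\delta)n},
\qquad\text{and}\qquad
|Df^n(x)|\ge\kappa\ \text{ if }\ d(f^nx)\le\delta .
\end{equation}

\subsubsection{Conditions along the critical orbits}\label{C4}
For $c\in\cC_0$ write $c_j=f^j(c)$. We assume that there is $\delta_0>0$
such that, for all $c\in\cC_0$,
\begin{equation}\tag{$\star$}
d(c_j)\ge3\delta_0\ \text{ for all }j\ge1,
\qquad\text{and}\qquad
\Theta(c):=\sum_{j\ge0}\frac{\partial_af_a(c_j)|_{a=0}}{Df^j(c_1)}\ne0 .
\end{equation}

\begin{remark}
Here is an example, for any constants $\ell$ and $\beta$. Let $\psi$ be
smooth and even, with $\psi(0)=0$, $\psi''(0)>0$, $\psi'>0$ on
$(0,\infty)$ and $\psi(x)=x$ for $x\ge1$. Take $R$ large and let $f$ be
odd and smooth off $0$, with
\[
f(x)=\tfrac89-\tfrac4R\,\psi\big(R(x-\tfrac59)\big)
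\quad\text{on }[\tfrac13,1],
\]
with $f'\ge2$ on $(0,\frac13]$, and with $f(x)=x^\ell-\frac89$ for small
$x>0$. The points $\pm\frac49$ are fixed, and
$\frac59\mapsto\frac89\mapsto-\frac49$. For $f_a=(1+a)f$ one finds
$\Theta(\pm\frac59)=\pm\frac{28}{27}$.

At distance at least $1/R$ from $\cC_0$ we have $|f'|\ge2$. Within $9/R$
of $\frac59$ we have $|f'|\ge\mathrm{const}\cdot R\,|f-\frac89|$, and the
following iterates are affine. So a vector in this region, or an interval
in it not containing $\frac59$, is expanded by $\mathrm{const}\cdot R$
before it leaves the $\frac1{18}$-neighbourhood of $-\frac49$. This gives
\eqref{ue} with $\kappa=1$. It also shows that every interval grows until
it meets $\cC$. It then covers a one-sided neighbourhood of $\frac49$ or
$-\frac49$, and later all of $(-\frac89,\frac89)$. Hence all our
conditions hold. Put $g_a^\pm(u)=\pm(f_a(u^{1/\ell}),(2+u)/4)$. Adding
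small multiples of $(y,0)$ gives embeddings $G_a^\pm$ with disjoint
images. With the signs dictated by orientation, they are realized by flows
as in the classical geometric model.
\end{remark}

\section{The main technical theorem}

\subsection{Good points and good parameters}
We shall call a point \emph{$n$-good} if, up to time $n$, it spends only a
small proportion $\alpha$ of its time recovering from visits to the folds
or passing near the equilibrium. We shall also define decreasing sets of
parameters $\Omega_n$. Roughly, $a\in\Omega_n$ if every fold whose effect
lasts longer than $n$ iterates is followed by an $n$-good orbit. Below,
$N$ is an integer of order $\log(1/\rho)$ and $|\cdot|$ denotes outer
Lebesgue measure.

\begin{theorem}\label{tech}
For suitable choices of the constants the following properties hold.
\begin{enumerate}
\item (Summable exclusions) $\Omega_N=[-\rho,\rho]$, and
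\[
|\Omega_n\setminus\Omega_{n+1}|\le\rho\,e^{-\alpha^2n/2}
\qquad\text{for all }n\ge N .
\]
\item (Abundance of good points) If $a\in\Omega_\infty=\bigcap_n\Omega_n$,
then some horizontal segment in $Q$ contains a set of positive length of
points which are $n$-good for every $n$.
\end{enumerate}
\end{theorem}

By (1), the complement of $\Omega_\infty$ in $[-\rho,\rho]$ has outer
measure at most $\rho^{1+\iota}$. In Section \ref{s:srb} we prove the
conclusions of the Main Theorem for all $a\in\Omega_\infty$.

\begin{remark}
Several of our tools have well-known sources. Binding periods and large
deviations come from \cite{BC}. So does the principle that strong
dissipation leaves few distinguishable critical points at each stage, see
also \cite{WY1}. The distortion sums and the counting of deep returns
follow Tsujii \cite{Tsu}, as do \cite{Tak,TW}. A description of critical
behaviour in terms of the derivative alone appears in \cite{PR}. The
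coordinates \eqref{cross} are Shilnikov's cross form \cite{SSTC}, and the
construction of the measure from hyperbolic times follows \cite{ABV}.
\end{remark}

\subsection{Definition of the parameter sets}

\subsubsection{Fixing the constants}
The letter $C$ and the symbols $\lesssim$, $\approx$, $O(\cdot)$ refer to
constants depending only on the model. Lemma \ref{outside} provides such a
constant $\lambda\in(0,\frac14)$, and we put $\chi=\lambda/10$. We then
choose
\[
\alpha,\quad\delta,\quad1/K,\quad\theta,\quad\rho,\quad b
\]
in this order, each one sufficiently small in terms of the previous ones.
The letter $\Lambda$ stands for large constants which may depend on
$\alpha$ and $\delta$ but not on the later choices. Both $C$ and $\Lambda$
may change from line to line. All parameters lie in $[-\rho,\rho]$.

\subsubsection{Notation}
We multiply the coordinate $y$ by $\epsilon^{1/3}$, so that $Q$ becomes a
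thin rectangle, and keep the notation $G^\pm_a$ and $T=T_a$. On each half
of $Q$ we have $T=\Psi\circ\Pi^{-1}$, where
\begin{equation}\label{cross}
\Pi(u,y,a)=(\pm u^{1/\ell},y),\qquad
\Psi(u,y,a)=G_a^\pm(u,yu^{\beta/\ell}).
\end{equation}
Both maps are $C^2$ up to $u=0$, because $\beta/\ell>1/\ell>2$. With
$b=C\epsilon^{1/3}$, which determines $\epsilon$, we have
\begin{gather}
\|\Psi-(\varphi^\pm_a(u),0)\|_{C^2}\le b,\qquad
|\det DT|=\ell|x|^{\beta+\ell-1}|\det DG^\pm_a|\le b,\label{small}\\
\|DT\|\lesssim|x|^{\ell-1},\qquad|\partial_aT|\lesssim1,\qquad
\|D^2_{(x,y,a)}T\|\lesssim|x|^{\ell-2}.\label{der}
\end{gather}
For $z\in Q$ we write $z_j=(x_j,y_j)=T^jz$ and
\[
w_j=DT^j(z)(1,0),\qquad W_j=|w_j|,\qquad
t(x)=1-\log|x|,\qquad t[i,j)=\sum_{i\le l<j}t(x_l).
\]
Thus $t$ is comparable to the return time of the flow, and
$\|DT\|\le e^{Ct}$. The chain rule gives the following crude bound.
\begin{enumerate}
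\item[(T)] If $n\ge1$ and $t[0,n)\le S$, then on the ball of radius
$e^{-CS}$ about $(z,a)$ the maps $T^j$, $j\le n$, are defined and have
$C^2$ norm at most $e^{CS}$, and $\det DT^j$ has $C^1$ norm at most
$b^je^{CS}$.
\end{enumerate}
When two orbits are compared, the second carries primes, and $\Delta$
means the primed quantity minus the unprimed one. A nonzero vector is
\emph{flat} if its slope is at most $\sqrt b$ in absolute value. We put
$U=\{z\in Q:d(x)<\delta\}$ and let $U_0$ be the union of the components of
$U$ corresponding to points of $\cC_0$.

\subsubsection{The initial time}
Put $D_j(c)=|Df^j(c_1)|$. By \eqref{ue} and $(\star)$, the ratio
$D_i(c)/D_j(c)$ is exponentially small in $j-i$. Fix a small constant
$\epsilon_0$ depending on the model. For small $\eta>0$ let $n_c(\eta)$ be
the largest $n$ such that $\eta D_j(c)\le\epsilon_0$ for all $j\le n$.
Then $D_{n_c(\eta)}(c)\approx1/\eta$ and $n_c(\eta)\approx\log(1/\eta)$.

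Suppose that $|a|\le\eta$, and that $x$ either lies within $\eta$ of $c_1$
or is the $f_a$-image of a point within $\sqrt\eta$ of $c$. The usual
distortion induction gives $|f_a^j(x)-c_{j+1}|\lesssim\eta D_j(c)$, these
distances add up to $O(\epsilon_0)$, and so
\begin{equation}\label{follow}
d(f_a^jx)\ge2\delta_0,\qquad|Df_a^j(x)|\approx D_j(c)
\qquad\text{for }j\le n_c(\eta).
\end{equation}
We set $N_c=n_c(\rho)$ and $N=\min_cN_c$, and take $\rho$ so small that
$\delta\ge e^{-\alpha N}$. Since $b$ is chosen after $\rho$, for
$\eta\ge\rho$ the estimates \eqref{follow} also hold for $T$ and the
horizontal vector, with $\delta_0$ in place of $2\delta_0$.

\subsubsection{Binding}
A \emph{state} is a pair $(z,v)$ with $z\in U_0$ and $v$ flat, for a given
parameter. The starred symbols $x_i^*$, $w_i^*$, $W_i^*$, $t^*$ then refer
to the orbit of $Tz$, with $w_0^*=(1,0)$. Let $\sigma(x)=-\log|x|$ if
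$|x|<\delta$ and $\sigma(x)=0$ otherwise, and put
\[
\gamma(x)=e^{\chi t(x)+\sigma(x)} .
\]
The \emph{binding period} of a state is
\[
p(z,v)=\min\{i\ge1:\ |DT^iv|\ge\gamma(x_0)\cdots\gamma(x_{i-1})\,|v|\}.
\]
It is infinite if there is no such $i$, which includes the case where the
orbit first ends on the line $x=0$. Since $|DTv|\lesssim\delta|v|$, we
always have $p\ge2$.

\subsubsection{Free times and good points}
Let $z\in Q$. The time $0$ is \emph{free}. If $k$ is free, the next free
time is $k^+=k+p(z_k,w_k)$ if $z_k\in U_0$, and $k^+=k+1$ otherwise. (The
vector $w_k$ is flat by Lemma \ref{free}.) A free time $k$ with $z_k\in U$
is a \emph{return}. It is \emph{critical} if $z_k\in U_0$ and
\emph{singular} otherwise. Its \emph{duration} is $r(k)=t[k,k^+)$, taken
to be infinite if $x_k=0$ or $p=\infty$. We define an envelope
$\oW_j\ge W_j$ by
\[
\oW_j=W_k\prod_{k\le l<j}\gamma(x_l)
\qquad\text{for $k$ free and }k\le j<k^+ .
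\]
The point $z$ is \emph{$n$-good} if $z_0,\dots,z_n$ are defined,
$d(x_j)\ge\delta_0$ for $j<\min\{n,N\}$, and
\[
\sum_{\text{returns }k\le j}r(k)\le\alpha j\qquad\text{for all }j<n .
\]

\subsubsection{The parameter sets}
A state $(z_0,v_0)$ has a \emph{past of length $n$} if it is the end of an
orbit $(z_j,v_j)_{-n\le j\le0}$ of the tangent map, in which some times,
including $0$, are \emph{marked} in such a way that:
\begin{enumerate}
\item[(P1)] if $k$ is marked, then $v_k$ is flat and
$|v_j|\le K^{k-j}|v_k|$ for all $j\le k$;
\item[(P2)] if $j<0$ and $k$ is the first marked time greater than $j$,
then either $t[j,k)\le K(k-j)$, or else $j$ is marked, $k=j+1$ and
$|x_j|<\delta$.
\end{enumerate}
A past can be truncated to any shorter length. We say that $a\in\Omega_n$
if the following holds for every $i\le n$:
\begin{quote}
if $(z,v)$ is a state with $p(z,v)>i$, and either $i\le N$ or the state
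has a past of length $\lceil\theta i\rceil$, then $Tz$ is $i$-good.
\end{quote}

\section{Area and expansion}

\subsection{Area estimates}
The first lemma takes the place of curvature estimates. Its constants do
not deteriorate near the singular line. Let $z,z'$ lie on the same side of
that line, with parameters $a,a'$ and tangent vectors $v,v'$. Denote
images under $T$ by a superscript $+$ and preimages under $\Pi$ by a hat,
and put $\hat d=|\Delta\hat z|+|\Delta a|$.

\begin{lemma}\label{area}
\emph{(a)} We have $|\hat v|\approx|v|+|v^+|$ and
$\hat d\approx|\Delta z|+|\Delta z^+|+|\Delta a|$. If $|x|,|x'|<\delta$,
then $\hat d\lesssim|\Delta y|+|\Delta z^+|+|\Delta a|$. If
$0<|v|\le\Lambda|v^+|$, then $v^+$ is flat.

\emph{(b)} With derivatives taken at $(z,a)$, let
$E=\Delta z^+-DT\,\Delta z-\partial_aT\,\Delta a$ and
$\tilde E=(v')^+-DT\,v'$. Then
\[
|v^+\wedge E|\lesssim b\,\hat d^{\,2}|\hat v|,\qquad
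|v^+\wedge\tilde E|\lesssim b\,\hat d\,|\hat v||\hat v'|,\qquad
|v^+\wedge\partial_aT|\lesssim b|\hat v| .
\]
In particular
\begin{align}
|v^+\wedge(v')^+|&\le b|v\wedge v'|+Cb\,\hat d\,|\hat v||\hat v'|,
\label{W1}\\
|v^+\wedge\Delta z^+|&\le b|v\wedge\Delta z|
+Cb\,(\hat d^{\,2}+|\Delta a|)|\hat v|.\label{W2}
\end{align}
\end{lemma}

\begin{proof}
The maps $\Pi$ and $\Psi$ are Lipschitz, and $\Pi$ preserves $y$. The
$u$-derivative of the first component of $\Psi$ is bounded away from zero
near $u=0$, and that of $\Pi$ is bounded away from zero elsewhere. This
gives the comparisons in (a). By \eqref{small} the second component of
$v^+$ is $O(b|\hat v|)$, which gives flatness.

Since $\Psi=T\circ\Pi$, each of $E$, $\tilde E$, $\partial_aT$ has the
form $V_\Psi-DT\,V_\Pi$, where $V_\Psi$ and $V_\Pi$ are the corresponding
expressions for $\Psi$ and $\Pi$. These are $O(R)$, with $R=\hat d^{\,2}$,
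$\hat d|\hat v'|$ and $1$ respectively, and the second component of
$V_\Psi$ is $O(bR)$. So $v^+\wedge V_\Psi=O(bR|\hat v|)$. The same bound
holds for $v^+\wedge DT\,V_\Pi=\det DT\cdot(v\wedge V_\Pi)$.
\end{proof}

\subsection{Expansion at free times}
If $z\notin U_0$ and $v$ is flat, then Section \ref{C2} and \eqref{small}
give
\begin{equation}\label{step}
|DTv|\gtrsim d(x)|x|^{\ell-2}|v|\gtrsim\delta|v| ,
\end{equation}
and so $DTv$ is flat.

\begin{lemma}\label{outside}
There is $\lambda\in(0,\frac14)$, depending only on the model, such that
if $n\ge1$, $z_0,\dots,z_{n-1}\notin U$ and $v$ is a flat unit vector,
then
\[
|DT^nv|\gtrsim e^{\lambda t[0,n)}\min_{j<n}d(x_j),
\qquad\text{and}\qquad
|DT^nv|\gtrsim e^{\lambda t[0,n)}d(x_0)^{-\lambda}\ \text{ if }z_n\in U .
\]
\end{lemma}

\begin{proof}
We first prove both bounds for all orbits of $f$, with $3\lambda$ in place
of $\lambda$, the second one whenever $d(x_n)\le\delta_1$. Here
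$\delta_1<\delta_0$ is a small constant depending on the model.

Let $0<d=d(x)\le\delta_1$. Put $q=1$ if $x$ is near $0$, and
$q=n_c(d^2)+1$ if $x$ is near $c\in\cC_0$. Then $|Df^q(x)|$ is comparable
to $d^{\ell-1}$ or, by \eqref{follow}, to $d^{-1}$. Also
$t[0,q)\lesssim\log(1/d)$. So for small $\delta_1$ and $\lambda$,
\[
|Df^q(x)|\ge d^{-1/2}\ge(2/\kappa)\,e^{3\lambda t[0,q)}d^{-3\lambda}.
\]
Now consider a stretch of $l\ge0$ iterates which stays outside the
$\delta_1$-neighbourhood of $\cC$ and then enters it. By \eqref{ue} its
derivative is at least
$\max\{\kappa,c(\delta_1)e^{\lambda(\delta_1)l}\}$. After decreasing
$\lambda$, this is at least $(\kappa/2)e^{3\lambda t[0,l)}$. An orbit with
$d(x_n)\le\delta_1$ consists of pieces of these two kinds in alternation,
and the second bound follows. A general orbit may end with an incomplete
piece. By \eqref{ue} and \eqref{follow} that piece satisfies the first
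bound, and so the whole orbit does.

Choose $n_\delta$ such that $\delta e^{\lambda n_\delta}$ is large. For
$n\le2n_\delta$ both bounds pass to $T$ by continuity, as $\rho$ and $b$
are small. The first gives $|DT^nv|\ge e^{2\lambda t[0,n)}$ for
$n_\delta\le n\le2n_\delta$, hence for all $n\ge n_\delta$. For such $n$
this exceeds $\delta^{-1}e^{\lambda t[0,n)}$, which implies both claims.
\end{proof}

\begin{lemma}\label{free}
The following hold for every orbit.
\begin{enumerate}
\item[(a)] At each free time $k$ the vector $w_k$ is flat. Each return has
$r(k)\gtrsim\log(1/\delta)$.
\item[(b)] If $k<m$ are consecutive returns, then
$W_m\ge e^{\chi r(k)/2+\lambda t[k^+,m)}W_k$.
\item[(c)] If $k$ is free and $j\le k$, then
$W_k\gtrsim\delta e^{\chi t[j,k)/2}\,\oW_j$.
\item[(d)] If $k$ is a critical return and $k\le j<k^+<\infty$, then
$t[j,k^+)\le\Lambda(k^+-j)$.
\end{enumerate}
In particular, at a critical return $k$ the state $(z_k,w_k)$ has a past
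of length $k$.
\end{lemma}

\begin{proof}
For a critical return $k$ and $k\le j<k^+<\infty$, the definition of $p$
gives
\begin{equation}\label{end}
W_{k^+}\ge\oW_j\prod_{j\le l<k^+}\gamma(x_l).
\end{equation}
Taking $j=k^+-1$ and using Lemma \ref{area}(a), we see that $w_{k^+}$ is
flat. With \eqref{step} this proves flatness by induction. The bound on
$r(k)$ is clear for singular returns. For critical ones it follows from
$W_k\le W_{k^+}\lesssim\delta e^{Cr(k)}W_k$.

By \eqref{step} and \eqref{end}, $W_{k^+}\ge e^{\chi r(k)}W_k$ for both
kinds of return. The factor $e^{\chi r(k)/2}$ absorbs the constant in the
second bound of Lemma \ref{outside}, which proves (b). For (c), use
\eqref{end} and Lemma \ref{outside} at the two ends of $[j,k]$, and (b) in
between.

Comparing \eqref{end} with \eqref{der}, and summing over $j\le l<k^+$, we
obtain
\[
\sum\sigma(x_l)\le(1-\ell)\sum\sigma(x_l)+(k^+-j)\log(C/\delta).
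\]
This gives (d). Finally, if we mark the free times, then (a), (c) and (d)
give (P1) and (P2) for large $K$.
\end{proof}

\subsection{Expansion along good orbits}

\begin{lemma}\label{good}
Let $z$ be $n$-good and $0\le j\le i\le n$. Then
\begin{enumerate}
\item[(a)] $\sum_{l<i}\sigma(x_l)\le\alpha i$,
$\ t[0,i)\lesssim i\log(1/\delta)$, and $|x_i|\gtrsim e^{-\alpha i}$ if
$i<n$;
\item[(b)] $W_i\gtrsim e^{\lambda t[0,i)/2}$ and
$\prod_{l<i}\gamma(x_l)\lesssim W_i^{1/4}$;
\item[(c)] $\|DT^{i-j}(z_j)\|\lesssim e^{C\alpha j}\,W_i/W_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every visit to $|x|<\delta$ is counted in the duration of a return. With
$\delta\ge e^{-\alpha N}$ this gives (a).

We prove the first bound in (b) together with
\begin{equation}\label{mono}
W_i\gtrsim e^{-C\alpha i}W_j .
\end{equation}
For $i\le N$ both follow from Lemma \ref{outside}. Let $i>N$, so that
$\delta\ge e^{-\alpha i}$, and let $k\le i$ be the last free time. Lemmas
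\ref{outside} and \ref{free} give
$W_k\gtrsim\delta e^{\lambda(t[0,k)-\alpha k)}$, and
$W_k\gtrsim\delta W_l$ for $l\le k$. If $k<i$, then $r(k)\le\alpha i$.
Since $W_{k^+}\ge W_k$, all the $W_l$ with $k\le l\le k^+$ then lie
between $e^{-Cr(k)}W_k$ and $e^{Cr(k)}W_k$. Both bounds follow for small
$\alpha$. The product in (b) is at most $e^{(\chi+\alpha)t[0,i)}$, and
$\chi+\alpha\le\lambda/8$.

In the orthonormal frames with first vectors $w_l/W_l$, the matrix of
$DT(z_l)$ is triangular, with diagonal entries $W_{l+1}/W_l$ and at most
$bW_l/W_{l+1}$ in modulus. Multiplying these matrices gives
\[
\|DT^{i-j}(z_j)\|\le\frac{W_i}{W_j}\Big(1+b^{i-j}\frac{W_j^2}{W_i^2}
+\sum_{l=j}^{i-1}b^{l-j}\|DT(z_l)\|\frac{W_j^2}{W_lW_{l+1}}\Big).
\]
By (a) and \eqref{mono} the bracket is
$\lesssim\sum_{l\ge j}b^{l-j}e^{C\alpha l}\lesssim e^{C\alpha j}$.
\end{proof}

\section{Binding}

\subsection{Approximate tangencies}
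In this subsection vectors are normalized as $v=(1,s)$. We call a state
\emph{$\tau$-tangent with index $i$} if $Tz$ is $i$-good and
\[
\max\{|v|,|DT^{i+1}v|\}\le\tau W_i^*|v| .
\]
It is \emph{$\tau$-tangent} if this holds for some $i$, or if
$\tau\ge\delta$.

\begin{lemma}\label{tangent}
\emph{(a)} If a state is $\tau$-tangent with index $i$, then
$|DT^{j+1}v|\lesssim\tau W_j^*+\sqrt b$ for $j\le i$.

\emph{(b)} Two $\tau$-tangent states in the same component of $U_0$
satisfy
\[
|\Delta x|\lesssim\tau+|\Delta a|+\sqrt b\,(|\Delta y|+|\Delta s|).
\]
\end{lemma}

\begin{proof}
At an $i$-good point write $DT^i(0,1)=\pi_iw_i+\mathbf n_i$ with
$\mathbf n_i\perp w_i$. If $w_i^\perp$ is $w_i$ rotated through a right
angle, then $\pi_0=0$ and
\[
\mathbf n_i=\det DT^i\cdot\frac{w_i^\perp}{W_i^2}=O(b^i),\qquad
\pi_{i+1}-\pi_i=\frac{\langle DT(z_i)\mathbf n_i,w_{i+1}\rangle}{W_{i+1}^2}.
\]
By (T) and Lemma \ref{good}, the function $\pi_{i+1}-\pi_i$ has $C^1$ norm
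at most $\Lambda^{i+1}b^i$ on the ball of radius $\Lambda^{-i-1}$ about
any $(i+1)$-good pair $(z,a)$. For two such pairs which are further apart
we use the bound on its values. Thus it is $\Lambda^{i+1}b^i$-Lipschitz on
the set of all such pairs, with a larger $\Lambda$. Summing, we find that
$\pi_i$ is bounded by $\Lambda$ and is $\Lambda$-Lipschitz on the set of
$i$-good pairs.

For a state such that $Tz$ is $i$-good, write $DTv=(v_1^+,v_2^+)$ and put
$\Phi_i=v_1^++\pi_i(Tz)v_2^+$. Then
$DT^{i+1}v=\Phi_iw_i^*+v_2^+\mathbf n_i^*$. By \eqref{small}, the functions
$v_1^+-Df_a(x)$ and $v_2^+$ of $(z,s,a)$ have $C^1$ norm $O(b)$. Hence
\begin{equation}\label{Phi1}
|\Phi_i|W_i^*\le|DT^{i+1}v|\le|\Phi_i|W_i^*+Cb^{i+1},\qquad
|\Phi_i-\Phi_j|\le(\Lambda b)^{j+1}\quad(j\le i),
\end{equation}
and for two such states in the same component of $U_0$,
\begin{equation}\label{Phi2}
\big|\Delta\Phi_i-\big(Df_{a'}(x')-Df_a(x)\big)\big|
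\le\Lambda b\,(|\Delta z|+|\Delta s|+|\Delta a|).
\end{equation}
Part (a) follows from \eqref{Phi1} and $W_j^*\le\Lambda^j$. Part (b) is
trivial if $\tau\ge\delta$. Otherwise let the indices be $i\le i'$. As
$(\Lambda b)^{i+1}\le1/W_i^*\le\tau$, we get
$|\Phi_i|+|\Phi_i'|\lesssim\tau$ from \eqref{Phi1}. Now use \eqref{Phi2}
and $f''(c)\ne0$.
\end{proof}

\subsection{The depth of a return}
Let $a\in\Omega_n$ and let $z$ be $n$-good. If $k<n$ is a critical return,
its binding period satisfies $p\le r(k)\le\alpha k$, and the state has a
past of length $k$. Therefore \emph{$z_{k+1}$ is $(p-1)$-good}. We define
\begin{equation}\label{tau}
\tau_k=\min\Big\{\delta,\ \min_{0\le i<p}
\frac{\oW_{k+1+i}}{W_kW_i^*}\Big\}.
\end{equation}
At the other free times $k<n$ we put $\tau_k=d(x_k)$. If $n\ge N$ is
itself a return, we put
\[
\tau_n=\min\big\{\delta,\ e^{-\min\{r(n),\alpha n\}/C_1}\big\},
\]
where $C_1$ is a large constant depending on the model.

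\begin{lemma}\label{depth}
At every return $k\le n$ considered above, either the return is singular
and $|x_k|\le\tau_k$, or $(z_k,w_k)$ is $\tau_k$-tangent. If $k<n$, then
$\log(1/\tau_k)\approx r(k)$.
\end{lemma}

\begin{proof}
For singular returns this follows from $|x_k|=e^{1-r(k)}$. Let $k<n$ be
critical. Tangency follows from \eqref{tau}, since
$\oW_{k+1+i}\ge\max\{W_k,W_{k+1+i}\}$. We have $\tau_k\ge e^{-Cr(k)}$
because $W_i^*\le e^{Cr(k)}$ and $r(k)\gtrsim\log(1/\delta)$. By Lemma
\ref{good}(b),
\begin{equation}\label{env}
\oW_{k+1+i}\lesssim W_k(W_i^*)^{1/4},\qquad\text{hence}\qquad
\tau_k\lesssim(W_i^*)^{-3/4}\qquad(i\le p-2).
\end{equation}
For $i=p-2$, Lemma \ref{good}(a) gives $r(k)\le C+2t^*[0,i)$. As $r(k)$ is
large, Lemma \ref{good}(b) now gives $\tau_k\le e^{-r(k)/C}$.

If $k=n$ is critical, take $i=\min\{p,\lceil\alpha n\rceil\}-2$. The point
$z_{n+1}$ is $(i+1)$-good because $a\in\Omega_n$. As in \eqref{env}, the
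state is $C(W_i^*)^{-3/4}$-tangent, and
$\min\{r(n),\alpha n\}\le C+2t^*[0,i)$. The claim follows if $C_1$ is
large.
\end{proof}

\subsection{Distortion}
Still assuming that $a\in\Omega_n$ and that $z$ is $n$-good, let $m\le n$
be free and put
\[
A_m=W_m+\sum_{\text{free }k<m}\frac{W_k}{\tau_k}.
\]
The next lemma says that the first $m$ iterates are close to their
linearization at scale $1/A_m$. It is essential that its constants do not
depend on $\delta$. Given another pair $(z',a')$, define
\begin{equation}\label{lin}
Y_0=\Delta z,\qquad Y_{j+1}=DT(z_j)Y_j+\partial_aT(z_j)\,\Delta a .
\end{equation}

\begin{lemma}\label{shadow}
Let $\eta>0$ and $\xi\ge0$, and put $h_j=\eta\oW_j+\xi$ and
$\vartheta=\eta A_m+\xi^2/\eta$. Suppose that $|Y_j|+|\Delta a|\le h_j$
for $j\le m$, and that $\vartheta$ is less than a small constant depending
on the model. Then $|\Delta x_j|\le|x_j|/2$ for $j<m$, and
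\[
|\Delta z_j-Y_j|+\eta|\Delta w_j|\lesssim\vartheta\,\eta\oW_j
\qquad\text{for }j\le m .
\]
\end{lemma}

\begin{proof}
We first check that $h_j\lesssim\vartheta|x_j|$ for $j<m$. By Lemma
\ref{good}, $\xi\le\vartheta W_m^{-1/2}\lesssim\vartheta|x_j|$. If $j$ is
free, then $\eta W_j\le\vartheta\tau_j\le\vartheta|x_j|$. Otherwise
$j=k+1+i$, with $k$ a critical return and $i\le p-2$. Then \eqref{env} and
Lemma \ref{good}, applied to $z_{k+1}$, give
$\eta\oW_j\lesssim\vartheta(W_i^*)^{-1/2}\lesssim\vartheta|x_j|$.

Let $R_j$ denote either $\Delta z_j-Y_j$ or $\eta\,\Delta w_j$. Then
$R_0=0$ and $R_{j+1}=DT(z_j)R_j+E_j$, where $E_j$ is the vector $E$ or
$\eta\tilde E$ of Lemma \ref{area}. We show by induction that both
sequences satisfy $|R_j|\le\eta\oW_j$. When this holds at $j<m$, we have
$|\Delta z_j|+|\Delta a|\le2h_j\le|x_j|/2$ and $\eta W_j'\le2h_j$. So
\eqref{der} gives
\begin{equation}\label{E}
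|E_j|\lesssim|x_j|^{\ell-2}h_j^2 .
\end{equation}
(The variation of $\ell$ with $a$ costs a bounded factor, since
$|\Delta a|\le|x_j|$.)

Suppose that the inductive bound holds up to a free time $k<m$. For $j<k$,
Lemmas \ref{area}(a) and \ref{free}(c) give
$\hat d_j+\eta|\hat w_j'|\le\Lambda h_k$ and $|\hat w_j|\le\Lambda W_k$.
By Lemma \ref{area}(b),
\[
|w_{j+1}\wedge R_{j+1}|\le b|w_j\wedge R_j|+\Lambda b\,h_k^2W_k .
\]
As $b$ is small, it follows that $R_k=\psi_kw_k+R_k^\perp$ with
$R_k^\perp\perp w_k$ and $|R_k^\perp|\le h_k^2$. We claim that, for
$k<j\le k^+$, the inductive bound up to time $j-1$ implies
\begin{equation}\label{block}
|R_j-\psi_kw_j|\lesssim\frac{h_k^2}{\tau_kW_k}\,\oW_j .
\end{equation}
If $z_k\notin U_0$, the left side is
$|DT\,R_k^\perp+E_k|\lesssim|x_k|^{\ell-2}h_k^2$, and \eqref{step} gives
the claim. If $k$ is a critical return, write $j=k+1+i$. Then
\[
R_j-\psi_kw_j=DT^{i+1}(z_k)R_k^\perp
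+\sum_{l=0}^iDT^{i-l}(z_{k+1+l})E_{k+l}.
\]
Lemma \ref{good}, applied to $z_{k+1}$, gives
$|x_{k+l}|\gtrsim e^{-\alpha l}$, $h_{k+l}\lesssim h_k(W_l^*)^{1/4}$ and
$\|DT^{i-l}(z_{k+1+l})\|\lesssim e^{C\alpha l}W_i^*/W_l^*$. By \eqref{E},
the norm of the right side is
\[
\lesssim h_k^2W_i^*\sum_{l\le i}e^{C\alpha l}(W_l^*)^{-1/2}
\lesssim h_k^2W_i^* .
\]
Now \eqref{block} follows from \eqref{tau}.

In particular $|\psi_{k^+}-\psi_k|\lesssim h_k^2/(\tau_kW_k)$. Summing over
the free times $k<j$, we obtain
\[
\frac{|R_j|}{\oW_j}\lesssim\sum_k\frac{h_k^2}{\tau_kW_k}
\lesssim\eta^2A_m+\xi^2\sum_k\frac1{\tau_kW_k}\lesssim\vartheta\eta .
\]
The last sum is bounded because $\tau_k\gtrsim e^{-C\alpha k}$ and
$W_k\gtrsim e^{\lambda k/2}$. For small $\vartheta$ this closes the
induction and proves the lemma.
\end{proof}

\section{Counting}

The definition of $\Omega_n$ involves uncountably many states. We now show
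that, up to a very small error, they lie on a controlled number of curves
which move slowly with the parameter. Vectors at time $0$ are again
written as $(1,s)$.

\begin{lemma}\label{count}
There is $L$, depending on $K$ but not on $\theta,\rho,b$, such that for
each $n\ge1$ the states with a past of length $n$, for all parameters
together, can be divided into at most $L^{4n}$ classes in each of which
\[
|\Delta s|\le|\Delta z|+|\Delta a|+b^{n/8},\qquad
|\Delta y-s\Delta x|\le b^{1/4}\big(|\Delta z|^2+|\Delta a|\big)+b^{n/8}.
\]
\end{lemma}

\begin{proof}
Choose a past for each state. For $j<0$ let $j+l_j$ be the first marked
time greater than $j$. The class records:
\begin{itemize}
\item the marked times, the signs of $x_{-n},\dots,x_0$, and the set of
$j$ for which the first alternative in (P2) holds;
\item the parameter, to within $L^{-n}$;
\item for $j=-n$ and for each marked $j<0$, the point $\hat z_j$ to within
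$L^{-l_j}$.
\end{itemize}
The numbers $l_j$ in the last item add up to $n$. So there are at most
$(CL^3)^n\le L^{4n}$ classes. If $L$ is large, (P2) and (T) show that any
two pasts in the same class satisfy
\begin{equation}\label{apriori}
\hat d_j\le L^{-l_j/2}\qquad\text{for all }j<0 .
\end{equation}

We claim that $M:=\max_jb^{|j|/4}\hat d_j$ is at most $\hat d_0+b^{n/8}$.
Suppose that the maximum is attained at some $j<0$, and put $l=l_j$ and
$k=j+l$. Maximality gives
\begin{equation}\label{max}
\hat d_i\le b^{-(j-i)/4}\hat d_j\quad(i<j),\qquad
|\Delta a|\le\hat d_k\le b^{l/4}\hat d_j .
\end{equation}
Let $L_0$ denote constants which depend on $K$ but not on $L$. We have
$|v_i|\le L_0^lK^{j-i}|v_j|$ for $i\le j$. Indeed, in the first alternative
of (P2) this follows from (P1) at time $k$ and $|v_k|\le e^{CKl}|v_j|$,
and in the second it is (P1) at time $j$. Iterating \eqref{W2} from $-n$
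to $j$ and using \eqref{max}, we get
\[
\omega:=\frac{|v_j\wedge\Delta z_j|}{|v_j|}
\le L_0^l\big(\hat d_j^{\,2}+|\Delta a|+(Kb)^{n+j}\big).
\]

Next we show that $\hat d_j\le L_0^l(\hat d_k+\omega+\hat d_j^{\,2})$. In
the first alternative, (T) and \eqref{apriori} give
\[
|DT^l(z_j)\Delta z_j|\le L_0^l(\hat d_k+\hat d_j^{\,2}),\qquad
\hat d_j\le L_0^l(|\Delta z_j|+|\Delta a|).
\]
The vector $\Delta z_j$ is within $\omega$ of a multiple of $v_j$, and
$|DT^lv_j|\ge K^{-l}|v_j|$, so the bound follows. In the second
alternative $v_j$ is flat, so
$|\Delta y_j|\lesssim\omega+\sqrt b\,\hat d_j$. The bound then follows from
Lemma \ref{area}(a), because $|x_j|,|x_j'|<\delta$.

Combining these estimates gives
\[
\hat d_j\le L_0^l\hat d_k+L_0^l\hat d_j^{\,2}+L_0^l(Kb)^{n+j}.
\]
By \eqref{max} and \eqref{apriori}, each of the first two terms is at most
$\hat d_j/4$ if $L$ is large and $b$ is small. Hence
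$M\le2(L_0K)^nb^{n/4}\le b^{n/8}$, and the claim is proved.

Finally we iterate \eqref{W1} and \eqref{W2} from $-n$ to $0$, using (P1)
at time $0$ and $\hat d_i\le b^{-|i|/4}M$. This gives
\[
|v_0\wedge v_0'|\le b^{1/2}M+C(K^2b)^n,\qquad
|v_0\wedge\Delta z_0|\le b^{1/3}(M^2+|\Delta a|)+C(Kb)^n .
\]
The left sides are $|\Delta s|$ and $|\Delta y-s\Delta x|$. Since $U_0$ is
away from the singular line, $\hat d_0\lesssim|\Delta z|+|\Delta a|$, and
the lemma follows.
\end{proof}

\section{Summability}

\subsection{Large deviations}
Both parts of Theorem \ref{tech} rest on the next lemma. The label
$\omega$ will be the parameter in one application and the horizontal
coordinate in the other.

\begin{lemma}\label{LD}
Let $n\ge N$ and $|\Theta|\approx1$. Consider a set of triples
$(\omega,a,z)$ such that $|\omega|\le\rho$, $a\in\Omega_n$, the point $z$
is $n$-good but not $(n+1)$-good, and $W_m\gtrsim1/\rho$ at each return
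$m\le n$. Suppose that any two triples with $W_n'\ge W_n/3$ and
$\eta:=|\Delta\omega|\ge W_n^{-5/4}$ satisfy $|\Delta a|\le\eta$ and, in
the notation \eqref{lin},
\begin{equation}\label{trans}
|Y_j-\Theta\,\Delta\omega\,w_j|
\le\tfrac14|\Theta|\,\eta W_j+\rho^{1/4}\sqrt\eta\qquad(j\le n).
\end{equation}
Then the set of labels $\omega$ has outer measure at most
$\rho\,e^{-\alpha^2n}$.
\end{lemma}

\begin{proof}
\emph{Types.} For each triple, $n$ is a return, and the durations of the
returns $m_1<\dots<m_q=n$ add up to more than $\alpha n$. Put
$H=\log(1/\delta)$, $B_0=-\infty$ and
\[
S_i=\log W_{m_i},\qquad\varrho_i=-\log\tau_{m_i},\qquad
V_i=S_i+\varrho_i,\qquad B_i=\log\sum_{l\le i}e^{V_l}.
\]
By Lemmas \ref{free}, \ref{good} and \ref{depth},
\begin{equation}\label{data}
\varrho_i\ge H,\qquad\sum_i\varrho_i\approx\alpha n,\qquad
S_{i+1}-S_i\gtrsim\varrho_i,\qquad0\le S_i\lesssim Hn .
\end{equation}
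In particular $q\le q_0:=C\alpha n/H$. The \emph{type} of a triple records
the times $m_i$, the components of $U$ containing the points $z_{m_i}$,
and the integer parts of $S_i$ and $\varrho_i$. The numerical data are
determined by three subsets of $[0,CHn]\cap\mathbb Z$ with at most $q_0$
elements each. So the number of types is at most
\begin{equation}\label{types}
\exp\big(Cq_0\log(CH^2/\alpha)\big).
\end{equation}

\emph{Forbidden distances.} Fix a type. Using one of its triples and a
large constant $C_2$ depending on the model, define the possibly empty
intervals
\[
I_i=\big[\max\{B_{i-1},V_i-\lambda\varrho_i\}+C_2,\ V_i-C_2\big].
\]
They are disjoint and in increasing order, since $B_{i-1}\ge V_l$ for
$l<i$. Using another triple of the type moves the endpoints by $O(1)$. We
claim that no two triples of this type have $-\log\eta\in I_i$, where
$\eta=|\Delta\omega|$.

Suppose that two do, and put $m=m_i$. If $k<m$ is free but not a return,
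and $m_l$ is the next return, then Lemma \ref{outside} gives
\[
W_k/\tau_k\lesssim e^{-\lambda(m_l-k)}\delta^{\lambda-1}W_{m_l}.
\]
The numbers $W_{m_l}$ grow geometrically. So
\[
A_m\lesssim e^{B_{i-1}}+\delta^{\lambda-1}W_m
\le e^{B_{i-1}}+e^{V_i-\lambda\varrho_i}.
\]
Our supposition therefore implies
\begin{equation}\label{range}
\eta A_m\lesssim e^{-C_2}\qquad\text{and}\qquad
\eta W_m\gtrsim e^{C_2}\tau_m .
\end{equation}
We have $\tau_m\ge e^{-C\alpha m}$, $W_m\le W_n$ and $m\ge N$. So the
second inequality and Lemma \ref{good}(b) give $\eta\ge W_n^{-5/4}$ and
$\sqrt\eta\le\eta W_m$. Hence \eqref{trans} holds. We apply Lemma
\ref{shadow} with $C\eta$ in place of $\eta$ and $\xi=\rho^{1/4}\sqrt\eta$,
so that $\vartheta\lesssim e^{-C_2}+\sqrt\rho$. It gives
\[
|\Delta z_m-\Theta\,\Delta\omega\,w_m|\le\tfrac12|\Theta|\eta W_m,
\qquad\hat d_j\le\Lambda\eta W_m\quad(j<m).
\]
As $w_m$ is flat, $|\Delta x_m|\approx\eta W_m$ and
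$|\Delta y_m|\lesssim\eta W_m$. The time $m$ is free for both orbits. So
\eqref{W1} and Lemma \ref{free}(c) show that the slopes of $w_m$ and
$w_m'$ differ by at most $\Lambda b\,\eta W_m$. Lemmas \ref{depth} and
\ref{tangent}(b) now give, for either kind of return,
\[
\eta W_m\lesssim\tau_m+\eta+\sqrt b\,\eta W_m .
\]
Since $W_m\gtrsim1/\rho$, we get $\eta W_m\lesssim\tau_m$. This contradicts
\eqref{range} if $C_2$ is large.

\emph{Their total length.} By \eqref{data}, the set
$Z=\bigcup_i[S_i,V_i]$ contains the disjoint intervals
$[S_i,S_i+\varrho_i/C)$. Thus $|Z|\gtrsim\alpha n$. Also
$Z\subset(-\infty,B_q]$. Only intervals of index at least $i$ meet
$(B_{i-1},B_i]$, and $B_i\le\max\{B_{i-1},V_i\}+\log2$. Hence
\[
|Z\cap(B_{i-1},B_i]|
\le\min\big\{\max\{V_i-B_{i-1},0\},\varrho_i\big\}+\log2
\le\lambda^{-1}(|I_i|+2C_2)+\log 2 .
\]
It follows that $\sum_i|I_i|\ge\alpha n/C-Cq_0$.

\emph{The measure.} Let $I_i=[I^-,I^+]$ be nonempty, and consider a set of
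labels of our type with diameter at most $e^{-J}$, where $J\le I^-$. It can
be cut into at most $2e^{I^--J}$ parts of diameter at most $e^{-I^-}$. By
the claim, each part then has diameter at most $e^{-I^+}$. We do this for
each nonempty $I_i$ in turn. We may start with $e^{-J}=C\rho$, because
$I^-\ge S_i$ and $e^{-S_i}\lesssim\rho$. So the labels of one type have
outer measure at most
\[
C\rho\,2^q\exp\Big(-\sum_i|I_i|\Big)\le C\rho\,e^{-\alpha n/C+Cq_0}.
\]
Multiply by \eqref{types}. Since $H^{-1}\log(CH^2/\alpha)\to0$ as
$\delta\to0$, the product is at most $\rho e^{-\alpha^2n}$ by our order of
choice of $\alpha$, $\delta$ and $\rho$.
\end{proof}

\subsection{Summable exclusions}
We begin with the initial iterates.

\begin{lemma}\label{start}
Let $(z,v)$ be a state near $c\in\cC_0$ with $p(z,v)>n$, where $n\le N_c$.
Then $d(x_j^*)\ge\delta_0$ and $W_j^*\approx D_j(c)$ for $j\le n$. If
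$n=N_c$, then $|x-c|\lesssim\sqrt\rho$.
\end{lemma}

\begin{proof}
Put $\eta=\max\{\rho,|x-c|^2\}$ and $i=n_c(\eta)$. By \eqref{follow} it is
enough to show that $i\ge n$. If $i<n$, then $\eta=|x-c|^2>\rho$, so
$|Df_a(x)|\approx\sqrt\eta$. By \eqref{follow} and the smallness of $b$,
the point $Tz$ is $i$-good, $W_i^*\approx1/\eta\ge\delta^{-2}$, and
$|DT^{i+1}v|\gtrsim(W_i^*)^{1/2}|v|$. Lemma \ref{good}(b) then gives
$p\le i+1\le n$, a contradiction.
\end{proof}

In particular $\Omega_N=[-\rho,\rho]$. Now let $n\ge N$ and
$a\in\Omega_n\setminus\Omega_{n+1}$. There is a state $(z,v)$, with
$v=(1,s)$, $p>n+1$ and a past of length $n_1=\lceil\theta(n+1)\rceil$,
such that $Tz$ is $n$-good but not $(n+1)$-good. Group these states by the
nearest critical point $c$ and by their class in Lemma \ref{count}. We
check that in each group the triples $(a,a,Tz)$ satisfy the hypotheses of
Lemma \ref{LD}, with $\Theta=\Theta(c)$.

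The time $n$ is a return for $Tz$. So Lemma \ref{start} gives $n>N_c$,
$|x-c|\lesssim\sqrt\rho$ and $W^*_{N_c}\approx1/\rho$, and there is no
return up to time $N_c$. By Lemmas \ref{outside} and \ref{free}(b),
$W_m^*\gtrsim1/\rho$ at all returns.

Take two states in the group with $(W_n^*)'\ge W_n^*/3$ and
$\eta=|\Delta a|\ge(W_n^*)^{-5/4}$. Since their binding periods exceed
$n+1$, Lemma \ref{good}(b) shows that both are $\tau$-tangent with index
$n$, where $\tau=C(W_n^*)^{-3/4}$. Using $W_n^*\le\Lambda^n$ and the choice
of $b$ after $\theta$, we have
\[
\tau\lesssim\rho^{3/4},\qquad b^{n_1/8}\le\tau^2\lesssim\rho^{1/4}\eta .
\]
Lemmas \ref{count} and \ref{tangent}(b) together give
$|\Delta z|\lesssim\tau+\eta$. Thus $|\Delta z|^2\lesssim\rho^{1/4}\eta$,
and Lemma \ref{count} gives $\Delta z=\Delta x\cdot v+O(\rho^{1/4}\eta)$.
Therefore
\[
Y_0=T_{a'}z'-T_az
=\Delta x\,DTv+\Delta a\,\partial_aT(z)+O(\rho^{1/4}\eta).
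\]
By Lemma \ref{good}(c), it follows that for $j\le n$
\[
Y_j=\Delta x\,DT^{j+1}v+\Delta a\,P_j+O(\rho^{1/4}\eta W_j^*),\qquad
P_j=\sum_{i=0}^jDT^{j-i}(z_{i+1})\,\partial_aT(z_i).
\]
By Lemma \ref{tangent}(a), the norm of the first term is
\[
\lesssim(\tau+\eta)(\tau W_j^*+\sqrt b)
\lesssim\rho^{1/4}\eta W_j^*+\sqrt{b\eta}.
\]

To estimate $P_j$, fix a large integer $J$ depending on the model. By Lemma
\ref{good}, the terms with $i>J$ contribute $O(e^{-\lambda J/4}W_j^*)$.
Let $\Theta_J$ be the sum of the terms of index at most $J$ in $(\star)$.
Since $|x-c|\lesssim\sqrt\rho$, the vector $P_J-\Theta_Jw_J^*$ tends to
zero uniformly as $\rho,b\to0$. We iterate it forward using Lemma
\ref{good}(c). For $j<J$ the vectors $P_j$ and $w_j^*$ are bounded.
Altogether
\[
|P_j-\Theta w_j^*|\le\tfrac18|\Theta|W_j^*+C\qquad(j\le n).
\]
As $\eta\le\sqrt{2\rho}\,\sqrt\eta$, these estimates give \eqref{trans}.

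Lemma \ref{LD} now shows that
$|\Omega_n\setminus\Omega_{n+1}|\le CL^{4n_1}\rho\,e^{-\alpha^2n}$. We
choose $\theta\le1/2$ with $L^{4\theta}\le e^{\alpha^2/4}$. Since $N$ is
large, part (1) of Theorem \ref{tech} follows.

\subsection{Abundance of good points}
Fix $a\in\Omega_\infty$ and $c\in\cC_0$, and consider the points
$z=(c_1+\omega,0)$ with $|\omega|\le\rho$. By \eqref{follow} they are
$N$-good and, as above, they have $W_m\gtrsim1/\rho$ at all returns. Here
$Y_j=\Delta\omega\,w_j$, so \eqref{trans} holds with $\Theta=1$. By Lemma
\ref{LD}, the points which fail to be $n$-good for some $n$ have measure
at most $\sum_{n\ge N}\rho e^{-\alpha^2n}<\rho$. The remaining points form
a Borel set $\Gamma$ of positive length. Theorem \ref{tech} is proved.

\section{The physical measure}\label{s:srb}

We fix $a\in\Omega_\infty$ and deduce the Main Theorem.

\subsection{Unstable arcs}
Call $m\ge1$ a \emph{hyperbolic time} for $z\in\Gamma$ if
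\[
\sum_{\text{returns }k\in[j,m)}r(k)\le\sqrt\alpha\,(m-j)
\qquad\text{for all }0\le j<m .
\]
Working backwards from $n$, we can cover the other times in $[1,n]$ by
disjoint intervals $(j,m]$ for which this inequality fails. So there are at
most $\sqrt\alpha\,n$ of them.

A hyperbolic time $m$ is free, since $k<m<k^+$ would imply $r(k)>m-k$. For
free $k<m$ we have $\tau_k\ge\min\{\delta,e^{-C\sqrt\alpha(m-k)}\}$, so
Lemma \ref{free}(c) gives $A_m\le\Lambda W_m$. The definition and Lemma
\ref{free}(d) give $t[j,m)\le\Lambda(m-j)$ for all $j<m$.

We apply Lemma \ref{shadow}, with $\xi=0$ and $\eta=1/(\Lambda W_m)$, to
the horizontal segment of radius $\eta$ about $z$. Its points satisfy
$|\Delta w_j|\le\oW_j/10$ for $j\le m$ and $|\Delta x_j|\le|x_j|/2$ for
$j<m$. So its image under $T^m$ is a graph over an interval containing
$[x_m-1/\Lambda,x_m+1/\Lambda]$. Along the backward orbit of any point of
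this graph, with tangent vector $v$,
\begin{equation}\label{back}
t[-j,0)\le\Lambda j,\qquad|DT^{-j}v|\le\Lambda e^{-\chi j/2}|v|
\qquad(1\le j\le m).
\end{equation}
By Lemma \ref{area}(a) the graph has flat tangents. By \eqref{W1} its slope
is Lipschitz with constant $\Lambda b\le1$.

Divide $[-1,1]$ into equal closed intervals of length less than
$1/\Lambda$. Let $\cG$ be the space of graphs in $Q$ over these intervals
which have flat tangents and $1$-Lipschitz slope. It is compact in the
$C^1$ topology. Let $\cG_m$ be the closed subset of those graphs on which
$T^{-m}$ is defined and \eqref{back} holds, and put
$\cG_\infty=\bigcap_m\cG_m$. We have shown that a point with hyperbolic
time $m$ lies in a horizontal segment which $T^m$ maps, with bounded
distortion, onto an element of $\cG_m$. For fixed $m$, two such segments
are equal or have disjoint interiors.

\subsection{The SRB measure}
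We use the following facts about compactly supported invariant measures of
$C^2$ flows in dimension three which have one positive and one negative
exponent almost everywhere. If such a measure is SRB, then so is almost
every ergodic component. The conditional densities are positive, so the
support contains the unstable manifold of almost every point
\cite[Theorem A and Section 6.1]{LY}. An ergodic SRB measure has a basin of
positive volume, by absolute continuity of the stable lamination \cite{PS}.

Let $\mu_n=\frac1n\sum_{m=1}^nT_*^m(\Leb|_\Gamma)$, and let $\nu_n\le\mu_n$
be the part of this sum which comes from hyperbolic times. The mass of
$\nu_n$ is at least $|\Gamma|/2$. By the previous subsection,
$\nu_n\le\int\Leb_{\mathfrak g}\,dP_n(\mathfrak g)$ for a measure $P_n$ on
$\cG$ of mass at most $\Lambda$, with
$P_n(\cG\setminus\cG_m)\le\Lambda m/n$. Passing to weak limits along a
subsequence, we obtain
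\[
0\ne\nu\le\mu,\qquad
\nu\le\int_{\cG_\infty}\Leb_{\mathfrak g}\,dP(\mathfrak g).
\]
By Lemma \ref{good}(a) and lower semicontinuity, $\int t\,d\mu<\infty$.
Hence $\mu$ gives no mass to the singular line and is $T$-invariant. Its
suspension $\tilde\mu$ is a finite, compactly supported invariant measure
of the flow. Let $\tilde\nu\le\tilde\mu$ be obtained by spreading $\nu$
along the flow for a short fixed time, and let $\tilde{\mathfrak g}$ be the
surface swept out by $\mathfrak g$ in that time.

Let $\mathcal R$ be the invariant set of Lyapunov regular points which have
a positive exponent and whose past visits to $Q$ satisfy $t(x_{-j})=o(j)$.
By \eqref{back} and the theorems of Birkhoff and Oseledets, $\tilde\nu$ is
carried by $\mathcal R$. Since $|\det DT|\le b$, almost every point of
$\mathcal R$ also has a negative exponent. If $\mathfrak g\in\cG_\infty$
and $\tilde{\mathfrak g}$ meets $\mathcal R$, then the lengths of the arcs
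$T^{-j}\mathfrak g$ decay exponentially, and so do the oscillations of the
return time on them. Hence $\tilde{\mathfrak g}$ lies in a single weak
unstable manifold.

Split $\tilde\mu|_{\mathcal R}$ into the part whose conditional measures on
strong unstable manifolds are absolutely continuous and the part whose
conditional measures are singular. This decomposition is unique, so both
parts are invariant. The second part is carried by a set
$Z\subset\mathcal R$ which meets each strong unstable manifold in a set of
length zero. By Fubini's theorem, $Z$ has zero area in every
$\tilde{\mathfrak g}$ with $\mathfrak g\in\cG_\infty$. Thus
$\tilde\nu(Z)=0$, and the first part dominates $\tilde\nu$.

Let $\mu_a$ be a typical ergodic component of the first part which gives
positive mass to the union of these surfaces. By the facts recalled above,
$\mu_a$ satisfies item (1) of the Main Theorem, and its support contains an
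arc $\mathfrak g\in\cG_\infty$.

\subsection{The equilibrium and the tangency}
By Section \ref{C2}, each of the finitely many intervals used to define
$\cG$ contains a compact subinterval which an iterate of $f$ maps
diffeomorphically onto a neighbourhood of $0$. It contains another which
is mapped in the same way onto a neighbourhood of some $c\in\cC_0$. These
choices are made before that of $K$. For small $\rho$ and $b$, an iterate
of $\mathfrak g$ therefore crosses the line $x=0$. This line lies in the
stable manifold of the equilibrium, so the equilibrium belongs to the
support of $\mu_a$.

Likewise the support contains a graph $\mathfrak g'\subset U_0$ over
$[c-1/\Lambda,c+1/\Lambda]$ which satisfies \eqref{back} for all $j$, with
a larger $\Lambda$. As before, it has flat tangents and $1$-Lipschitz
slope. We require $K\ge\Lambda$. Then each point of $\mathfrak g'$, with
its tangent vector $v=(1,s)$, is a state with pasts of all lengths, in
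which only the time $0$ is marked.

We construct points $\zeta_i\in\mathfrak g'$ such that $T\zeta_i$ is
$i$-good and $\Phi_i(\zeta_i)=0$. Since $\Phi_0=Df_a(x)+O(b)$, there is
such a point $\zeta_0$ with $x=c+O(\rho)$. Given $\zeta_i$, we see from
\eqref{Phi1} that its tangent vector satisfies
\begin{equation}\label{contr}
|DT^{j+1}v|\le(\Lambda b)^{j+1}\qquad(j\le i).
\end{equation}
Consider the subarc of $\mathfrak g'$ of radius $b^{(i+1)/2}$ about
$\zeta_i$. By (T), its tangent vectors satisfy $|DT^{j+1}v|<1$ for
$j\le i$, so $p>i+1$ on it. Since $a\in\Omega_\infty$, its image consists
of $(i+1)$-good points. By \eqref{Phi2}, $\Phi_{i+1}$ is continuous and
monotone on the subarc, with $|\Delta\Phi_{i+1}|\gtrsim|\Delta x|$. By
\eqref{Phi1}, $|\Phi_{i+1}(\zeta_i)|\le(\Lambda b)^{i+1}$. So $\Phi_{i+1}$
has a zero $\zeta_{i+1}$ in the subarc.

The points $\zeta_i$ stay within $O(\sqrt b)$ of $\zeta_0$ and converge. By
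Lemma \ref{good}(a) the orbit of the limit never meets the singular line.
Its tangent vector satisfies \eqref{contr} and \eqref{back} for all $j$.
This proves item (2).

\subsection{Periodic orbits}
Consider a periodic orbit of $T$. We claim that its points have arbitrarily
large free times. Otherwise, let $m$ be the largest free time of any of
them, attained by $z$. Then $m$ is a critical return with $p=\infty$, and
the state $(z_m,w_m)$ has a past of length $m$. Either $m+1\le N$ or
$\lceil\theta(m+1)\rceil\le m$, so $z_{m+1}$ is $(m+1)$-good. This point
then has a free time greater than $m$, a contradiction.

By Lemma \ref{free}(c), the orbit has a Lyapunov exponent at least $\chi/2$
under $T$. The other exponent is negative because $|\det DT|\le b$. This
proves item (3) and completes the proof of the Main Theorem.

\subsection{Final remarks}
As in \cite{BC,WY1}, the dissipation we need depends on the parameter
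interval. We therefore do not show that, in a fixed family of flows, the
parameter at which the hooks first appear is a density point of good
parameters, as is known for the interval maps of \cite{LV}. Nor do we
verify the hypotheses for the Lorenz equations themselves. Finally, the
basin of $\mu_a$ is only shown to have positive volume. By analogy with
\cite{BV}, one expects it to contain almost every orbit through $Q$.

\end{document}
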